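\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\EE}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\dia}[1]{\langle #1\rangle}\newcommand{\zz}{\mathfrak z}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}
\title{Torsion subgroups of elliptic curves in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. The possible groups $E(K)_{\tors}$ are known for $d\le 6$. We prove that in every degree
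\[\#E(K)_{\tors}\ll_\eps d^{5/4+\eps}.\]
The bound is unconditional and concerns the whole torsion subgroup, cyclic or not. Along the way we bound the N\'eron--Tate heights of rational divisors on the curves $X_1(M,N)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Then $E(K)_{\tors}\cong\Z/M\Z\oplus\Z/N\Z$ for some $M\mid N$, and $E$ gives a non-cuspidal point of degree at most $d$ on the modular curve $X_1(M,N)$. The groups that occur were found by Mazur \cite{Maz} for $d=1$, and by Kenku--Momose \cite{KeMo} and Kamienny \cite{Kam} for $d=2$. The next case is the following.

\begin{theorem}[Derickx--Etropolski--van Hoeij--Morrow--Zureick-Brown \cite{DEHMZ}]\label{cubic}
If $d=3$, then $E(K)_{\tors}$ is $\Z/N\Z$ with $N\le16$ or $N\in\{18,20,21\}$, or $\Z/2\Z\oplus\Z/2N\Z$ with $N\le7$.
\end{theorem}

Derickx and Najman \cite{DN} have since treated $d=4$, and Najman \cite{N5,N6} has treated $d=5,6$. In general degree, Merel \cite{Mer} proved that the list of groups is finite; see also Yap \cite{Yap}. The explicit forms of Merel's theorem are exponential in $d$.

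\begin{theorem}[Oesterl\'e, see \cite{DKSS}; Parent \cite{Par}]
If $E(K)$ has a point of order $p^n$, with $p$ prime, then $p\le(3^{d/2}+1)^2$ and $p^n\le129(5^d-1)(3d)^6$.
\end{theorem}

A polynomial bound has long been conjectured; see \cite{CP2}. Such bounds are known for curves with everywhere good reduction \cite{HS}, with bounded Szpiro ratio \cite{Pet}, or with complex multiplication \cite{CP1}. Derickx and Stoll \cite{DS} bound torsion primes linearly in $d$, assuming conjectures on analytic ranks of newforms.

\subsection{Statement of main result}
\begin{thmx}\label{main}
For every $\eps>0$ there is a constant $C_\eps$ such that
\[\#E(K)_{\tors}\le C_\eps\,[K:\Q]^{5/4+\eps}\]
for every number field $K$ and every elliptic curve $E/K$.
\end{thmx}

Thus every non-cuspidal point of $X_1(M,N)$, sporadic or not, has degree $\gg_\eps(MN)^{4/5-\eps}$, and only $O_\eps(d^{5/4+\eps})$ groups occur in degree $d$.

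Curves with complex multiplication can have $\gg d\log\log d$ torsion points \cite{Bre}, and this is the expected maximal order. We do not reach it: the best exponent is left between $1$ and $5/4$. We also do not compute $C_\eps$, so Theorem \ref{main} does not replace the exact lists for $d\le6$.

\subsection{Strategy}
Put $Q=MN$. Suppose that $X_1(M,N)$ has a point of small degree $d$ whose $j$-invariant has height $h$. The sum of its conjugates is a rational divisor $D$. We prove three estimates, stated here for $M=1$ and up to factors $Q^\eps$.
\begin{itemize}
\item The N\'eron--Tate height of $D$ is at most $d^2h/Q$. This is much less than $dh$, so the conjugates must meet one another unusually often.
\item A rank computation with $\ell$-adic integrals gives $h\ge Q^3/d^2$.
\item An interpolation determinant, together with the first estimate, gives $h\le d^3/Q$.
\end{itemize}
The last two force $d^5\ge Q^4$.

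Several ideas are borrowed. We use the winding quotient, as in \cite{Mer}, and the operator $T_\ell-\ell\dia\ell-1$, as in \cite{DEHMZ,DKSS,DS}. The height inequalities are modelled on those of Mumford \cite{Mum} and Vojta \cite{Voj}, and the determinant on Laurent's method \cite{Lau}. The closest earlier use of such inequalities is by Parent \cite{Par2}, who bounded heights of quadratic points on $X_0(p)$ under a conjecture of Brumer.

\subsection{Outline of paper}
Section \ref{s2} sets up a hypothetical counterexample, and Section \ref{s3} collects estimates for Green functions. The three estimates are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. Section \ref{s7} combines them.

\subsection{Conventions}
We write $A\lessapprox B$ if $A\ll_\eps Q^\eps B$ for every $\eps>0$, and $A\approx B$ if also $B\lessapprox A$. A sum $\sum_v$ runs over the places of a sufficiently large number field, with the weights that make heights absolute. For a point $x$ of a modular curve, $h(x)$ is the Weil height of $j(x)$; it is $0$ at a cusp. The part of $T_n$ given by cyclic isogenies is $T_n^{\cyc}$, so $T_n=\sum_{k^2\mid n}\dia kT^{\cyc}_{n/k^2}$.

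\section{Background}\label{s2}

\subsection{Results that we quote}
Besides the standard theory of modular curves and newforms, we use the following.
\begin{enumerate}
\item[(R1)] If $f$ is a newform of weight two and $L(f,1)\ne0$, then $A_f(\Q)$ is finite \cite[Corollary 14.3]{Kato}.
\item[(R2)] For an odd primitive character $\chi$ modulo $Q$, let $E_\chi=\frac12L(0,\chi)+\sum_n\sum_{m\mid n}\chi(m)q^n$. The cuspidal part of $E_\chi E_{\chi'}$ is a combination of lifts of newforms $f$ with $L(f,1)\ne0$ \cite{BG}.
\item[(R3)] An isogeny of degree $n$ changes $h(j)$ by at most $10+12\log n$ \cite[Theorem 1.1]{Paz}.
\item[(R4)] If $E$ has complex multiplication and $d\ge3$, then $\#E(K)_{\tors}\ll d\log\log d$ \cite{CP1}.
\item[(R5)] One always has $\#E(K)_{\tors}\ll d\,(h(j(E))+\log 2d)$.
\end{enumerate}
The last bound is the argument of Hindry and Silverman \cite{HS}, with the local estimates of \cite[\S3]{Pet}. There are $n\ge\#E(K)_{\tors}/576$ torsion points whose differences have N\'eron function at least $1/288$ at one infinite place. At every other place the sum over the differences is at least $-\frac n{12}\log^+|j|_v$, less $O(n\log 2n)$ if $v\mid\infty$. The total is zero, which gives (R5).

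\subsection{A hypothetical counterexample}
Assume from now on that Theorem \ref{main} is false. Use (R4), and enlarge the fields by extensions of bounded degree. We obtain $\eps_1>0$ and a sequence of closed points $\mathbf x$ on curves $X_1(M,N)$, coming from elliptic curves $E$ without complex multiplication, such that
\begin{equation}\label{setup}
16M\mid N,\qquad Q:=MN\to\infty,\qquad d:=\deg\mathbf x\le Q^{4/5-\eps_1}.
\end{equation}
Call an elliptic curve \textsf{admissible} if it is isogenous to a conjugate of $E$ by an isogeny whose degree divides a power of $Q$. Call a divisor admissible if it is effective, $\Q$-rational and supported on such curves.

\begin{lemma}\label{centre}
We may assume that there is a set $S_0$ of at most $\log_2Q$ primes such that no two admissible curves are linked by a cyclic isogeny of degree $n>1$ prime to $Q$ and to $S_0$.
\end{lemma}
\begin{proof}
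We follow Elkies \cite{Elk}. Let $K=\Q(\mathbf x)$, and let $\mathcal G\supset G_K$ be the stabilizer in $G_\Q$ of the geometric isogeny class of $E$. For $p\nmid Q$, it acts on the $p$-isogeny tree. The orbit of $E$ is finite, and is a point for almost all $p$. Its centre is a vertex or the midpoint of an edge, and $G_K$ fixes the path from $E$ to the centre.

After a $K$-isogeny of degree prime to $Q$, each orbit is therefore one vertex or two adjacent vertices. The action on it is a character $\psi_p\colon\mathcal G\to\{\pm1\}$ trivial on $G_K$. These characters generate a group of order at most $d$; let $S_0$ index a basis. An element fixing $E$ in the trees for $S_0$ then fixes it in the tree for every $p\nmid Q$.
\end{proof}

Put $h=h(j(E))$. By (R5), $h\gg Q^{1/5}$.

\section{Green functions on modular curves}\label{s3}

Let $X/\overline\Q$ be a connected modular curve of level dividing $Q$, and let $I$ be the degree of $j$ on $X$. We map $x$ to $x-j^*(\infty)/I$ in $\operatorname{Jac}(X)\otimes\Q$. Write $\langle\,,\rangle$ for the N\'eron--Tate pairing and $\hat h(D)=\langle D,D\rangle$. Cusps map to $0$ by Manin--Drinfeld.

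At finite places we use potential theory on Berkovich curves \cite{Thu}. Let $I\mu_v$ be the pullback by $j$ of the Haar probability measure on the unit circle if $v\mid\infty$, and of the Dirac mass at the Gauss point otherwise. Let $g_v$ be the symmetric Green function with $dd^cg_v(\cdot,y)=\mu_v-\delta_y$ and $\int g_v(\cdot,y)\,d\mu_v=0$. Put $g=\sum_vg_v$.

Summing $g_v$ over a fibre of a map of modular curves over the $j$-line gives the Green function of the target. On the $j$-line it is $\log^+|a|_v+\log^+|b|_v-\log|a-b|_v$. Apply N\'eron's decomposition to $x-j^*(a)/I$ and $y-j^*(b)/I$, where $a,b$ are roots of unity. This gives
\begin{equation}\label{pair}
\langle x,y\rangle=\frac{h(x)+h(y)}I-g(x,y)\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{green}
We have $g_v\ge-\kappa_v/I$, where $\kappa_v\ge0$ and $\kappa:=\sum_v\kappa_v\ll\log Q$.
\end{lemma}
\begin{proof}
By summing over fibres we may take $X=X(Q)$. By the minimum principle we may take both arguments in the support of $\mu_v$.

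Let $v\mid\infty$. The hyperbolic Green function is $G=2\pi\int_0^\infty(K_t-1/V)\,dt$, where $K_t$ is the heat kernel and $V=\pi I/3$. On $|j|=1$, the value $K_1(x,x)$ is bounded by its analogue in level one. Selberg's bound $3/16$ for the spectral gap then gives $K_t-1/V\ll\exp(-3t/16)$ there for $t\ge1$. Since $K_t\ge0$, we get $G\ge-O(\log I)/I$. The function $I\int G(\cdot,y)\,d\mu_v(y)$ is pulled back from a fixed function on the $j$-line. Hence $g_v=G+O(1/I)$ on $|j|=1$.

Let $v\mid p$ and $p^k\,\|\,Q$. If $k=0$, then $\mu_v$ is a point mass and $g_v\ge0$. Otherwise, by the irreducibility of Igusa curves \cite[Chapter 13]{KM}, its support has one point $\zeta_C$ for each cyclic $C\subset(\Z/p^k)^2$ of order $p^k$. It corresponds to the component on which $C$ is the canonical subgroup. Let $\Delta_C$ be the modular unit $\Delta(E/C)/\Delta(E)$, and put
\[u=(p-1)^{-1}\log|\Delta_C^p/\Delta_{pC}|_v .\]
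On $|j|_v\le1$ we have $u\ll k\log p$. On the disc about a cusp, $u$ equals $-\log|q|_v$ up to a constant, unless $C=\mu_{p^k}$ there. In that case the coefficient $-1$ becomes $p^k+p^{k-1}-1$. Replace $u$ on each such disc by its boundary value. The new function has Laplacian $\pm I(\mu_v-\delta_{\zeta_C})$. Hence $g_v(\cdot,\zeta_C)\ll k\log p/I$.
\end{proof}

Let $\varrho_v=1$ for finite $v$ and $\varrho_v=\exp(-4\pi)$ otherwise. A cusp $c$ of width $w_c$ is the centre of a disc $|q|_v<\varrho_v$ with parameter $q^{1/w_c}$. Put $\lambda_v(x,c)=w_c^{-1}\log(\varrho_v/|q(x)|_v)$ on this disc, and $\lambda_v(x,c)=0$ outside it. By the minimum principle, $g_v+\kappa_v/I$ dominates the Green function of the disc. Also $\sum_cw_cg_v(x,c)=\log^+|j(x)|_v$. Therefore
\begin{equation}\label{cusp}
g_v(x,c)-\lambda_v(x,c)\ge-\frac{\kappa_v}I,\qquad\sum_cw_c\sum_v\bigl(g_v(x,c)-\lambda_v(x,c)\bigr)=O(1).
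\end{equation}
Since $g(x,c)=h(x)/I$ by \eqref{pair}, we have $\sum_v\lambda_v(x,c)\le(h(x)+\kappa)/I$.

\begin{lemma}\label{adj}
If $X$ covers $X_0(4)$ and has $n_\infty$ cusps, then
$\hat h(x)\ge(\frac16-\frac{n_\infty}I)h(x)-O(\log Q)$.
\end{lemma}
\begin{proof}
We may assume $x$ is not a cusp. Its fibre over $X_0(4)$ consists of $I/6$ distinct points whose sum has class zero. So \eqref{pair} gives $\hat h(x)\ge\sum_yg(x,y)-h(x)/3$, where $y$ runs over the other points of the fibre.

Let $w_c'$ be the ramification index of $c$ over $X_0(4)$. If $x$ lies in the disc about $c$, so do its $w'_c-1$ rotations. The Green function of the disc, summed over them, is at least $(w'_c-1)\lambda_v(x,c)-\log^+|w'_c|_v$. Hence
\[\sum_yg(x,y)\ge\sum_c(w'_c-1)\sum_v\lambda_v(x,c)-O(\log Q).\]
Now $X_0(4)$ has genus zero, three cusps, and degree $6$ over the $j$-line. So $\sum_cw'_c\sum_v\lambda_v(x,c)=h(x)/2+O(1)$, and the lemma follows.
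\end{proof}

Let $F$ be a modular form of even weight $k$ in each of $n$ variables. Put
\[|F|_v(\mathbf z)=|F(\mathbf z)|_v\prod_a\max\bigl(|\Delta(z_a)|_v,|E_4(z_a)^3|_v\bigr)^{-k/12}.\]
Let $\|F\|_v$ be its supremum, and let $\hgt F=\sum_v\log\|F\|_v$. At a finite place, $\|F\|_v$ is the largest absolute value of a coefficient in an expansion at the cusps. The product formula gives $\sum_v\log|F|_v(\mathbf z)=-\frac k{12}\sum_ah(z_a)$ whenever $F(\mathbf z)\ne0$. Taking the $j(z_a)$ to be roots of unity shows that $\hgt F\ge0$ for $F\neq0$.

\begin{lemma}\label{liou}
Let $X$ cover $X_0(4)$. Suppose that $F$ vanishes to order $m$ along $z_a=z_b$ for all pairs $\{a,b\}$ in a set $\mathcal E$, and that $F(x_1,\dots,x_n)\ne0$. Then
\[m\sum_{\{a,b\}\in\mathcal E}g(x_a,x_b)\le\hgt F+\frac k{12}\sum_a\bigl(h(x_a)+\kappa\bigr).\]
\end{lemma}
\begin{proof}
The form $f=F(\cdot,x_2,\dots,x_n)$ has $kI/12$ zeros $y$, and $\log|f|_v(x_1)+\sum_yg_v(x_1,y)=\int\log|f|_v\,d\mu_v$. Lemma \ref{green} gives
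\[\log|f|_v(x_1)+m\sum_{\{1,b\}\in\mathcal E}g_v(x_1,x_b)\le\log\sup|f|_v+k\kappa_v/12.\]
Move $x_1$ to a point approaching the supremum, and repeat with the remaining variables. Then sum over $v$.
\end{proof}

\section{Heights of rational divisors}\label{s4}

For $M'\mid N'$, let $U(M',N')\subset\operatorname{GL}_2(\hat\Z)$ consist of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $a\equiv1\ (M')$, $c\equiv0\ (M'N')$ and $d\equiv1\ (N')$. An isogeny of degree $M'$ identifies its modular curve with $X_1(M',N')$ over $\Q$.

Let $\mathcal V=\varinjlim_U\operatorname{Pic}^0(X_U)(\Q)\otimes\C$. Give it the N\'eron--Tate pairing, summed over the geometric components of $X_U$ and divided by the total degree $\deg j$. Then $\mathcal V$ is a unitary representation of $\operatorname{GL}_2(\mathbb A_f)$. It is a direct sum of representations $\pi$ attached to newforms of weight two. If $\pi$ has conductor $q$, its new vector lies in $J_1(q)(\Q)\otimes\C$. So by (R1), \emph{every such $\pi$ has central $L$-value zero}.

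For a divisor $D$ on $X_U$, put $\beta(D)=\deg D/\deg j$, and let $h(D)$ be the largest height of a point of $D$. Define
\[R(M',N')=\sup_D\frac{\|D\|^2}{\beta(D)^2\,(h(D)+\log Q)},\]
where $D$ runs over the admissible divisors of level $U(M',N')$. This is finite.

\begin{theorem}\label{small}
We have $R(M,N)\lessapprox Q$.
\end{theorem}

The proof occupies this section. Suppose that $R(M,N)\ge Q^{1+2\eps}$ along a subsequence, with $0<\eps<1/10$. Implied constants may depend on $\eps$.

\subsection{The spectral measure}
Among the pairs with $M'N'\mid Q$, let $(M_0,N_0)$ maximize $R(M',N')/(M'N')^{1+\eps}$. Put $q_0=M_0N_0$ and $\eta=1/R(M_0,N_0)$. Then
\[\eta\le Q^{-\eps}/q_0.\]
Choose $D$ of this level attaining at least half of the supremum. Let $\EE$ be the average over $\pi$ with weights $\|D_\pi\|^2/\|D\|^2$, where $D_\pi$ is the isotypic component.

Let $S$ consist of $S_0$, the primes dividing $Q$, and the primes up to $\log Q$. As $\#S\ll\log Q$,
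\begin{equation}\label{S}
\sum_{p\in S}p^{-1/2}\log p\ll(\log Q)^{2/3},\qquad\sum_{p\in S}p^{-1/4}\log p=o(\log Q).
\end{equation}
\emph{In this section all Hecke and diamond indices are prime to $S$.} Such integers $n\le Q^{10}$ satisfy $\sum_{k\mid n}1/k\ll1$. Put $\zz=\log Q\prod_{p\in S}(1-1/p)$. For fixed $z>0$ we have $\sum n^{-1-z/\log Q}\sim\zz/z$. Hence $\sum_{n\le Q^y}1/n=(y+o(1))\zz$, uniformly for bounded $y\ge0$.

Let $a_n$ and $\chi(b)$ be the eigenvalues of $T_n$ and $\dia b$, viewed as functions of $\pi$. For $n>1$, the divisors $D$ and $\dia bT_n^{\cyc}D$ are disjoint by Lemma \ref{centre}. So \eqref{pair}, Lemma \ref{green} and (R3) give a form of Mumford's inequality:
\begin{equation}\label{mum}
\EE[\chi(b)a_n]\ \text{is real and at most}\ 1_\square(n)+O(\eta n)\qquad(n\le Q^{10}).
\end{equation}
Here $1_\square$ is the indicator function of the squares.

Every $\pi$ with a $U(M_0,N_0)$-fixed vector has conductor dividing $q_0$. Indeed, its central character has conductor dividing $N_0$. Decomposing the fixed space under $\operatorname{diag}(\hat\Z^\times,1)$ shows that a twist of $\pi$ by a character modulo $M_0$ has conductor dividing $q_0$. Now use \cite[Proposition 3.1]{AL}:
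\begin{equation}\label{twist}
\operatorname{cond}(\pi\otimes\psi)\mid\operatorname{lcm}\bigl(\operatorname{cond}\pi,\ (\operatorname{cond}\psi)^2,\ \operatorname{cond}\psi\cdot\operatorname{cond}\chi\bigr).
\end{equation}

\subsection{A large sieve}
\begin{lemma}\label{sieve}
Let $u=\sum_{n\le Y}c_na_n/\sqrt n$, with $Y\le Q$.
\begin{enumerate}
\item $\EE|u|^2\ll(1+\eta Y^2)\sum|c_n|^2$.
\item For $q\mid q_0$, the $\pi$ of conductor $q$ contribute $\lessapprox\bigl((q/q_0)^\eps+\eta Y^2q_0/q\bigr)\sum|c_n|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The matrix $G=(\EE[a_m\bar a_n]/\sqrt{mn})$ is real and positive semidefinite. By \eqref{mum} and the Hecke relations, it is bounded above entrywise by
\[B_{mn}=C\,1_\square(mn)\frac{\gcd(m,n)}{\sqrt{mn}}+C\eta\sqrt{mn}.\]
The symmetric matrix $B-G$ has nonnegative entries, so its norm is its largest eigenvalue. This is at most $\|B\|$, as $G$ is semidefinite. Thus $\|G\|\le2\|B\|$.

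The second summand of $B$ has norm $O(\eta Y^2)$. To the first, apply Schur's test with the weights $\prod_{p^2\mid n}(\log p)^{-1}$. In row $m$, the Euler factor at $p$ is $1+O(\log p/p)$ if $p^2\mid m$, and $1+O(1/(p\log p))$ otherwise. Since $m\le Q$ and $p>\log Q$, the product is bounded.

(2) Put $N'=\gcd(q,N_0)$ and $M'=q/N'$, and let $\mathrm{pr}$ be the average over $U(M',N')$. We construct a random element $\gamma\in\prod_{p\mid Q}\operatorname{GL}_2(\Q_p)$, corresponding to isogenies of degree $Q^{O(1)}$, such that
\begin{equation}\label{frame}
\|W\|^2\lessapprox(q_0/q)\operatorname*{avg}_\gamma\|\mathrm{pr}\,\gamma W\|^2
\end{equation}
for each $\pi$ of conductor $q$ and each $W\in\pi^{U(M_0,N_0)}$.

This can be done one prime at a time. Let $n,j,m,m'$ be the valuations at $p$ of $q_0,q_0/q,M_0,M'$, so that $m'=\max(0,m-j)$. If $j=0$, the two groups agree at $p$, and we take $\gamma_p=1$. Otherwise put $m''=\max(m,1)$ and use the Kirillov model \cite{Cas}. There $W$ is a function supported on $\Z_p$ and invariant under $1+p^{m''}\Z_p$. We have $\|W\|^2=\sum_{i\ge0}A_i$, where $A_i=\int_{\Z_p^\times}|W(p^iy)|^2d^\times y$.

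Each $\Z_p^\times$-eigencomponent of $W$ is a vector of level $p^n$ in a twist of $\pi$. For $i>n$, its values at $p^i$ therefore obey a recurrence of order at most two, with roots of modulus at most $p^{-1/2}$. Hence $\|W\|^2\ll\sum_{i\le n}A_i$.

Take $\gamma_p=\left(\begin{smallmatrix}p^i&b\\0&1\end{smallmatrix}\right)$, with $0\le i\le n$ and $b\in p^{-m''}\Z_p$ uniformly distributed. By \eqref{twist}, for each character $\psi$ modulo $p^{m'}$, the new vector of $\pi\otimes\psi^{-1}$ gives a vector $W_\psi\in\pi^{U(M',N')}$. These vectors are orthogonal, have bounded norm, and satisfy $W_\psi=\psi$ on $\Z_p^\times$. Apply Parseval's identity in $b$ and keep only the unit classes modulo $p^{m''}$. This gives
\[\operatorname*{avg}_b\sum_\psi|(\gamma_pW,W_\psi)|^2\ge\frac{\varphi(p^{m'})}{\varphi(p^{m''})}A_i\ge p^{-j}A_i.\]
The loss at $p$ is $O((n+1)p^j)$, which proves \eqref{frame}.

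Up to a positive scalar, $D'=\mathrm{pr}\,\gamma D$ is admissible. It satisfies $\beta(D')=\beta(D)$ and $h(D')\le h(D)+O(\log Q)$. The choice of $(M_0,N_0)$ gives $\|D'\|^2\ll(q/q_0)^{1+\eps}\|D\|^2$. View $u$ as a Hecke operator. The proof of (1), applied to $D'$, gives
\[\|uD'\|^2\ll\bigl((q/q_0)^{1+\eps}+\eta Y^2\bigr)\|D\|^2\sum|c_n|^2.\]
Since $u$ commutes with $\mathrm{pr}\,\gamma$, the claim follows from \eqref{frame}.
\end{proof}

\subsection{Moments of $L$-functions}
Put $L(s)=\sum a_nn^{-1-s}$ and $\bar L(s)=\overline{L(\bar s)}$. Then $L(0)=0$ for every $\pi$ that occurs.

Fix $\xi>0$, and let $\mathcal P$ be the set of primes outside $S$ in $(Q^\xi,Q^{\mathrm e\xi}]$, where $\mathrm e=\exp(1)$. Thus $\sum_{p\in\mathcal P}1/p\to1$. For fixed $r\ge0$ with $r\xi\le\eps/100$, put
\[P_r=\sum_{p_1,\dots,p_r\in\mathcal P\text{ distinct}}\frac{a_{p_1\cdots p_r}}{p_1\cdots p_r}.\]

\begin{lemma}\label{moment}
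For $\sigma\ge-1/4$,
\[\bigl(\EE|P_rL(\sigma+it)|^2\bigr)^{1/2}\ll_{r,\xi}\sqrt\zz\,\exp(3|t|)\max\bigl(1,(q_0Q^{o(1)})^{-\sigma}\bigr).\]
For fixed $\eps'>0$ and $|t|\le1$, the $\pi$ of conductor at most $q_0Q^{-\eps'}$ contribute $o(1)$ to $\EE|P_rL(it)|^2$.
\end{lemma}
\begin{proof}
Write the full $L$-function as $L(s)/E_S(s)$. Let $\phi$ be the Laplace transform of an even real Gevrey function supported in $[-\eps/16,\eps/16]$, with $\phi(0)=1$ and with decay $\exp(-|\operatorname{Im}z|^{9/10})$ on vertical lines. If $\pi$ has conductor $q$ and $s=it$, the approximate functional equation gives
\[|L(s)|\le\left|\int_{(1)}\frac{E_S(s)}{E_S(s+w)}L(s+w)\Bigl(\frac{\sqrt q}{2\pi}\Bigr)^w\frac{\Gamma(1+s+w)}{\Gamma(1+s)}\phi(w\log Q)\frac{dw}w\right|.\]
By \eqref{S}, the ratio of Euler factors is $Q^{o(1)}$ for $\operatorname{Re}w\ge0$. Moving the line far to the right, we may therefore truncate $L(s+w)$ at any $Y\ge\sqrt q\,Q^{\eps/8}$, with error $O(Q^{-10}\exp(2|t|))$.

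Then move the line to $\operatorname{Re}w=1/\log Q$. There, again by \eqref{S}, the ratio of Euler factors is $\exp(O(|w\log Q|^{3/4}))$. So the kernel multiplying the truncated series has a majorant, independent of $\pi$, whose integral is $O(\exp(2|t|))$.

By the Hecke relations, $P_r$ times the truncated series equals $\sum_k\chi(k)k^{-1}u_k$. Here $k$ runs over products of at most $r$ primes of $\mathcal P$, and $u_k=\sum c_na_n/n$ has bounded coefficients and length at most $YQ^{3r\xi}$. Lemma \ref{sieve}(1), with $Y=\sqrt{q_0}\,Q^{\eps/8}$, gives the case $\sigma=0$. Lemma \ref{sieve}(2), with $Y=\sqrt q\,Q^{\eps/8}$, gives the last assertion. The case $\sigma>0$ follows by Phragm\'en--Lindel\"of. The case $\sigma<0$ then follows from the functional equation and \eqref{S}.
\end{proof}

Put $A(u,v)=a_{uv}\bar\chi(v)/(uv)$. Then $\overline{A(u,v)}=A(v,u)$, and
\begin{equation}\label{hecke}
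\frac{a_m\bar a_n}{mn}=\sum_{k\mid\gcd(m,n)}\frac1kA(m/k,n/k).
\end{equation}

\begin{lemma}\label{origin}
We have $\sum_{1<uv\le Q^{\eps/10}}|\EE A(u,v)|=o(1)$.
\end{lemma}
\begin{proof}
Let $n\le Q^{\eps/10}$. With $\mu$ the M\"obius function,
\[\sum_ka_{nk}k^{-1-s}=L(s)\sum_{l\mid n}\mu(l)\chi(l)l^{-s}a_{n/l},\]
which vanishes at $s=0$. Let $V$ have Mellin transform $\exp(s^2)/s$, so that $0\le V\le1$ and $V(0)=1$. Put $Y=q_0Q^{\eps/2}$. Shifting to $\operatorname{Re}s=-1/4$ and using Lemma \ref{moment}, we get
\[\sum_k\EE[\chi(b)a_{nk}]\,V(k/Y)/k\ll nQ^{-\eps/9}.\]
Bound the terms with $k>1$ from above by \eqref{mum}; those with $nk>Q^{10}$ are negligible. This bounds the term $k=1$ from below. Together with \eqref{mum} it gives $|\EE[\chi(b)a_n]|\ll1/n^*+nQ^{-\eps/9}$, where $n^*$ is the squarefree part of $n$. Now divide by $n$ and sum, recalling that all prime factors exceed $\log Q$.
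\end{proof}

\subsection{Passing to the limit}
Take all limits along a fixed nonprincipal ultrafilter on our sequence. Put $x_n=\log n/\log Q$ and $\rho=\lim x_{q_0}\le1$. A \textsf{multiplier} $c$ is a choice, for each $Q$, of a convex combination of the functions $\chi(b)$. For $B=cP_r$, put
\[\hat G_B(z,w)=\lim\zz^{-1}\EE\bigl[B\,L(z/\log Q)\,\bar L(w/\log Q)\bigr].\]
By Lemma \ref{moment} and Paley--Wiener, this is the Laplace transform of a distribution $G_B$ supported on $[0,\rho]^2$. Let $\Phi$ be a compactly supported Gevrey function whose Fourier transform decays like $\phi$. Fourier inversion gives
\begin{equation}\label{test}
G_B(\Phi)=\lim\zz^{-1}\sum_{m,n}\frac{\EE[Ba_m\bar a_n]}{mn}\Phi(x_m,x_n).
\end{equation}
The tails of the inversion integral are controlled by Lemma \ref{moment} up to $(\log Q)^2$, and by the convexity bound beyond.

For fixed real $t$, the functional equation and \eqref{S} give
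\[L(it/\log Q)=\omega_\pi\bigl(\exp(-itx_q)+o(1)\bigr)\bar L(-it/\log Q),\qquad|\omega_\pi|=1.\]
By the last assertion of Lemma \ref{moment}, we may replace $x_q$ by $\rho$ in the limit. Hence $G_B$ is invariant under the reflection $\iota(x,y)=(\rho-y,\rho-x)$. So $H_B=(\partial_x+\partial_y)G_B$ satisfies
\begin{equation}\label{refl}
\iota_*H_B=-H_B,\qquad\hat H_B(0,w)=0,
\end{equation}
the second identity because $L(0)=0$.

We next compute $H_B$ on $\Omega=\{x+y<\rho+\eps/2\}$. By \eqref{mum}, the positive parts of the numbers $\EE[cA(u,v)]$ with $1<uv\le Q^{\rho+0.9\eps}$ sum to $o(1)$. Take $\Phi\ge0$ supported in $x+y\le\rho+0.9\eps$, and equal to $1$ where $x,y\ge0$ and $x+y\le\rho+0.8\eps$. For $B=c$, the expression under the limit in \eqref{test} is bounded uniformly in $c$. Inserting \eqref{hecke}, we obtain
\[\sum_{uv\le Q^{\rho+0.7\eps}}|\EE[cA(u,v)]|\ll1.\]
So for $s\le r$ we may define finite real measures on $\Omega$ by
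\[\nu_{s,c}=-\lim\sum_{p_1,\dots,p_s\in\mathcal P\text{ distinct}}\ \sum_{u,v}\EE[cA(p_1\cdots p_su,v)]\,\delta_{(x_u,x_v)}.\]
They have the following properties.
\begin{enumerate}
\item[(a)] They are nonnegative, except that $\nu_{0,c}$ may have a negative atom, of size at most $1$, at the origin.
\item[(b)] The measure $\nu_{0,1}$ is independent of $\xi$ and symmetric in $x$ and $y$. Its atom at the origin is exactly $-1$, by Lemma \ref{origin}.
\item[(c)] If $(x,y)$ lies in the support of $\nu_{s,c}$ and $x+y+3s\xi<\rho+\eps/2$, then the support of $\nu_{0,c}$ contains a point $(x',y)$ with $x\le x'\le x+3s\xi$. This is because each term of $\nu_{0,c}$ is used boundedly often in $\nu_{s,c}$.
\end{enumerate}

By \eqref{hecke}, \eqref{test} and the asymptotic formula for $\sum1/k$, the distribution $H_B$ equals $\lim\sum\EE[BA(u,v)]\delta_{(x_u,x_v)}$ on $\Omega$. For squarefree $n$,
\[\frac{a_n}nA(u,v)=\sum_{\substack{n=n_0n_1n_2\\n_1\mid u,\ \gcd(n_1,v)=1,\ n_2\mid v}}\frac{\chi(n_1)}{n_1n_2}A(n_0u/n_1,v/n_2).\]
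When this is summed over $n$, the coprimality and distinctness conditions involving $n_1$ and $n_2$ can be dropped at a cost $O(Q^{-\xi})$. Hence, on $\Omega$,
\begin{equation}\label{expand}
-H_{cP_r}=\sum_{s+s_1+s_2=r}\frac{r!}{s!\,s_1!\,s_2!}\operatorname*{avg}_{n_1,n_2}\bigl(\nu_{s,c\chi(n_1)}\text{ translated by }(x_{n_1},x_{n_2})\bigr).
\end{equation}
Here $n_i$ is a product of $s_i$ primes of $\mathcal P$, each chosen with weight $1/p$, and the average is taken before the limit.

We have $\rho>0$. Otherwise $H_1=\delta_{(0,0)}$ by (b), contradicting \eqref{refl}. Put $\eps_0=\min(\eps,\rho)/2$. On the strip $|x+y-\rho|<\eps_0$, the measure $\nu_{0,c}=-H_c$ is nonnegative and changes sign under $\iota$. \emph{It therefore vanishes on the strip.}

From now on assume $r\xi\le\eps_0/50$, and restrict all the measures to $x+y<\rho+\eps_0/2$. By (c), they are supported in $x+y\le\rho-\eps_0$. By \eqref{expand}, $H_{cP_r}$ vanishes near the line $x+y=\rho$.

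\subsection{End of the proof of Theorem \ref{small}}
Consider polynomials in a variable $T$ whose coefficients are linear combinations of multipliers. Define a linear functional on them by $\hat\nu_{z,w}(cT^s)=\int\exp(-zx-wy)\,d\nu_{s,c}$. For real $w$, put
\[\Xi(w)=\sum_{p\in\mathcal P}\frac{\chi(p)}p\exp(-wx_p),\qquad\Pi(w)=\lim\sum_{p\in\mathcal P}\frac1p\exp(-wx_p).\]
By \eqref{expand}, the part of $-H_{cP_r}$ below the line $x+y=\rho$ has Laplace transform $\hat\nu_{z,w}\bigl(c(T+\Xi(z)+\Pi(w))^r\bigr)$. So \eqref{refl} gives
\[\hat\nu_{0,w}\bigl(f(T+\Xi(0)+\Pi(w))\bigr)=\exp(-\rho w)\,\hat\nu_{-w,0}\bigl(f(T+\Xi(-w)+1)\bigr)\]
for every such polynomial $f$ of degree at most $r$. Taking $f=c(T-\Xi(0))^r$, we obtain
\begin{equation}\label{key}
\hat\nu_{0,w}\bigl(c(T+\Pi(w))^r\bigr)=\exp(-\rho w)\,\hat\nu_{-w,0}\bigl(c(T+1+\Xi(-w)-\Xi(0))^r\bigr).
\end{equation}
We use this identity three times.

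\emph{Marginals.} Take $r=0$ and let $w\to\pm\infty$. This shows that $\nu_{0,c}$ gives total mass zero to each coordinate axis. By (a), both of its marginals are therefore nonnegative. By (b), the $y$-marginal of $\nu_{0,1}$ is nonzero; let $y_0$ be the least point of its support. Taking $r=s$ and $w\to+\infty$ shows that $\nu_{s,1}$ gives mass zero to the line $y=0$. By (c), its $y$-marginal is supported in $[y_0,\infty)$.

\emph{Total mass.} Put $\mathcal M_r=\sup_c\sum_s\binom rs\|\nu_{s,c}\|$, which is finite. Differentiating \eqref{key} at $w=0$ gives
\[\sum_s\binom rs\int(\rho-x-y)\,d\nu_{s,c}\le6r\xi\,\mathcal M_r .\]
The left side is at least $\eps_0\sum_s\binom rs\|\nu_{s,c}\|-2$. Hence $\mathcal M_r\le3/\eps_0$, \emph{uniformly in $r$ and $\xi$}.

\emph{The contradiction.} Take $\xi=\eps_0/(200r)$, so that $\mathcal M_{4r}\le3/\eps_0$. Let $c=1$ and $w>0$. Then $\Xi(-w)-\Xi(0)$ is a positive multiple of a multiplier, so all terms on the right of \eqref{key} are nonnegative. One of them is $\exp(-\rho w)\hat\nu_{-w,0}(1)$, which equals $\hat\nu_{0,w}(1)$ by the case $r=0$. Use $\Pi(w)\le\exp(-\xi w)$ for $s\le r/2$, and $\binom rs\le4^{-s}\binom{4r}s$ for $s>r/2$. We get
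\[\hat\nu_{0,w}(1)\le\sum_s\binom rs\Pi(w)^{r-s}\hat\nu_{0,w}(T^s)\le\frac3{\eps_0}\exp(-y_0w)\bigl(\exp(-\eps_0w/400)+2^{-r}\bigr).\]
Let $r\to\infty$ and then $w\to\infty$. It follows that the $y$-marginal of $\nu_{0,1}$ is supported in $[y_0+\eps_0/400,\infty)$, contrary to the definition of $y_0$. \qed

\section{Lower bounds for the height via cusps}\label{s5}

\begin{proposition}\label{lower}
We have $\displaystyle h\gtrapprox\frac{Q^2}{dM}\max\Bigl(1,\frac Q{dM}\Bigr)$.
\end{proposition}

\subsection{Intersections with cusps}
Fix a small $\eps>0$. Let $(M',N')$ be $(M,N)$ or $(1,Q)$. Let $D$ be a non-cuspidal closed point of $X_1(M',N')$, of degree $d'\le Q^{1-\eps}$ and height $h'=h+O(\log Q)$. Each geometric component has $I\approx M'N'^2$.

There are at least $M'\varphi(N')/2$ closed cusps $c$ of width $N'$, and each has exactly one point on every component. Fix $x\in D$, and let $c_x$ be the point of $c$ on its component. Define $n_c$ by
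\[\log n_c=d'\sum_{v\nmid\infty}\lambda_v(x,c_x).\]

\begin{lemma}\label{nc}
The $n_c$ are positive integers, and each prime divides at most $d'$ of them. Moreover $\log n_c\ll d'h/I$, and $n_c>1$ for at least half of the $c$.
\end{lemma}
\begin{proof}
At a finite place of $\Q(x)$ contributing to $n_c$, a rational point has order $N'>4$ in the component group. So the reduction is split multiplicative, and $N'$ divides the valuation of the Tate parameter. This gives integrality. Each place contributes to at most one $c$. The upper bound was noted after \eqref{cusp}.

The cusps $c_x$ have total width $\gtrapprox I$. So \eqref{cusp} shows that $\sum_v(g_v-\lambda_v)(x,c_x)\lessapprox1/I$ for three quarters of them. The archimedean terms $\lambda_v(x,c_x)$ vanish for all but $d'$ of them. Since $g(x,c_x)=h'/I$ and $h'\gg Q^{1/5}$, the last assertion follows.
\end{proof}

Taking $D=\mathbf x$ gives $h\gtrapprox MN^2/d=Q^2/(dM)$.

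To finish the proof of Proposition \ref{lower}, we may assume $dM\le Q^{1-\eps}$. Let $P_1,P_2$ be the marked points of $E$, of orders $M,N$. A preimage of $P_2$ under the dual isogeny $E/\dia{P_1}\to E$ has order $Q$. This gives a closed point $D$ of degree $d'\le dM$ on $X_1(Q)$. Put $k=\lfloor Q^{1-\eps/2}/d'\rfloor$. By Lemma \ref{nc}, and since $\eps$ is arbitrary, it suffices to derive a contradiction from
\begin{equation}\label{smallnc}
\max_c\log n_c\le kQ^{-\eps/2}.
\end{equation}

\subsection{An $\ell$-adic integral}
On $X_1(Q)$, let $C_0$ be the set of cusps of width $Q$, and $C_1$ the set of cusps where the marked point lies in $\mu_Q$. The group $(\Z/Q)^\times/\pm1$ permutes each set simply transitively. The cusps of $C_0$ are rational, and Frobenius at $\ell\nmid Q$ acts on $C_1$ as $\dia\ell$.

Let $\ell\nmid Q$ be a prime with $\ell\le(\log Q)^{4/\eps}$. Put $\mathcal T=T_\ell-\ell\dia\ell-1$. By Eichler--Shimura, $\mathcal TD$ reduces to the zero divisor modulo $\ell$. For a differential $\omega$ with at most simple poles at the cusps, define $\Lambda(\omega)=\int_{\mathcal TD}\omega$ by integrating on each residue disc, with a fixed branch of the $\ell$-adic logarithm. By (R1), $\Lambda$ kills the lifts of every newform with $L(f,1)\ne0$.

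\begin{lemma}\label{eis}
There is a constant $\theta$ such that, for all functions $f$ with divisor supported on $C_0\cup C_1$,
\[\Lambda(df/f)=\sum_{c\in C_0}\ord_c(f)\,\theta_c,\qquad\text{where }\theta_c=\theta+(\ell-1)\log(n_c/n_{c/\ell}).\]
\end{lemma}
\begin{proof}
Put $f'(y)=f(\mathcal Ty)$, so that $\Lambda(df/f)=\log f'(D)$. By Eichler--Shimura, the transpose of $\mathcal T$ kills $C_1$ and acts on $C_0$ as $(\ell-1)(1-\dia\ell^{-1})$. So the divisor of $f'$ is supported on $C_0$.

At any finite place, the discs about the cusps of $C_0$ share one boundary point. It corresponds to the component where the marked point is \'etale \cite[Chapter 13]{KM}. Hence $\log|f'|_v+\sum_c\ord_c(f')\lambda_v(\cdot,c)$ is harmonic, and therefore constant.

Suppose that $f=f_0/(f_0\circ\dia b)$. Then $f'$ is defined over $\Q$ and these constants vanish, so $f'(D)=\pm\prod_cn_c^{\ord_cf'}$. This gives the formula for such $f$. By Manin--Drinfeld, their divisors span the $\Q$-divisors of degree zero on both $C_0$ and $C_1$. The constant $\theta$ accounts for the one remaining dimension.
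\end{proof}

\subsection{A rank computation}
Use the Fricke involution to identify $C_0$ with the diamond orbit of $i\infty$. Since $\chi$ is primitive, $E_\chi$ vanishes at the cusps outside $C_0\cup C_1$. Put $b_\chi=L(0,\chi)/2$. By (R2) and Lemma \ref{eis}, with a suitable labelling of $C_0$ by $(\Z/Q)^\times/\pm1$,
\begin{equation}\label{matrix}
\Lambda\bigl(E_\chi E_{\chi'}\,dq/q\bigr)=b_\chi b_{\chi'}\sum_{c\in C_0}\chi\chi'(c)\,\theta_c.
\end{equation}
Say that a matrix is \textsf{degenerate modulo $\ell^n$} if it is the sum of a matrix of rank $\lessapprox Q^{1-\eps/2}$ and a matrix whose entries have valuation at least $n$.

The left side of \eqref{matrix} is degenerate modulo $\ell^{5k}$. Indeed, consider a residue disc in which $T_\ell D$ has degree $n$. The points of $\mathcal TD$ in it have coordinates of valuation at least $1/n$. The $E_\chi$ have integral expansions there. So modulo $\ell^{5k}$, the integral over the disc depends only on the first $O(nk)$ coefficients of $E_\chi$ and $E_{\chi'}$. The total rank is $O(\ell d'k)$.

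The numbers $2Qb_\chi$ are nonzero algebraic integers of size at most $Q^2$, and they are permuted by Galois. So all but $O(Q\log Q/k)$ of them have valuation at most $k$. Hence the matrix $\bigl(\sum_c\chi\chi'(c)\theta_c\bigr)$ is degenerate modulo $\ell^{3k}$.

For each $p\mid Q$, choose $u_p\ne1$ in $(\Z/Q)^\times$ with $u_p\equiv1\pmod{Q/p}$. Let $B$ be the set of products of distinct $u_p$. Then $\#B\lessapprox1$, and $B\cap-B=\emptyset$ because $16\mid Q$. View $(1-[-1])\prod_p(1-[u_p])$ as a function on $(\Z/Q)^\times$. It takes the values $\pm1$ on $\pm B$ and vanishes elsewhere. It and its translates are combinations of odd primitive characters, with denominators dividing $\varphi(Q)$.

Test the matrix on translates with disjoint supports. The result is a diagonal matrix with entries $\sum_{b\in B}\theta_{bc}$, which is degenerate modulo $\ell^k$. A diagonal matrix whose entries have valuation less than $k$ stays invertible under any change modulo $\ell^k$. Any $n$ translates include $n/(\#B)^2$ with disjoint supports. Therefore $\sum_{b\in B}\theta_{bc}\equiv0\pmod{\ell^k}$ for all but $\lessapprox Q^{1-\eps/2}$ cusps $c$.

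Put $m_c=\prod_{b\in B}n_{bc}$. For these $c$, the positive rational numbers $m_c/m_{c/\ell}$ have congruent logarithms modulo $\ell^k$. Discard the $\lessapprox d'$ cusps with $\ell\mid m_cm_{c/\ell}$. The $(\ell-1)$th powers of the remaining ratios are congruent modulo $\ell^k$, so they are equal by \eqref{smallnc}. The common ratio is $1$, since a prime divides at most $d'\#B$ of the $m_c$. Thus
\[m_c=m_{c/\ell}\quad\text{for all but }\lessapprox Q^{1-\eps/2}\text{ cusps }c.\]

Counting products of distinct allowed primes $\ell$ gives at least $Q^{1-\eps/2}$ integers $n<Q/2$. For each of them, $m_c=m_{c/n}$ for all but $o(\varphi(Q))$ cusps. By Lemma \ref{nc}, some $c$ with $m_c>1$ satisfies this equality for half of these $n$. A prime factor of $m_c$ then divides more than $d'\#B$ of the numbers $m_{c'}$. This contradiction proves Proposition \ref{lower}. \qed

\section{Upper bounds for the height via the square of the curve}\label{s6}

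\subsection{A nef class}
Let $F_1,F_2$ be the fibre classes on $X\times X$, and let $\Delta_X$ be the diagonal.

\begin{lemma}\label{nef}
There is $a\lessapprox Q$ such that $a(F_1+F_2)-\Delta_X$ is nef for $X=X_1(Q)$, and for every curve obtained from it by successive quotients by groups of automorphisms.
\end{lemma}
\begin{proof}
The class on a quotient $X/G$ pulls back to the sum of the translates of the class on $X$ by $1\times G$. So let $X=X_1(Q)$; its genus is $g_X\le Q^2$.

Let $B\ne\Delta_X$ be a $\Q$-irreducible curve with degrees $b_1,b_2>0$ over the two factors, and put $b=b_1+b_2$. We must show that $B\cdot\Delta_X\lessapprox Qb$. Let $\psi$ be the endomorphism of the Jacobian induced by $B$, and put $\|\psi\|^2=\operatorname{tr}(\psi\psi^\dagger)$. Then
\[B\cdot\Delta_X=b-\operatorname{tr}\psi\le b+\sqrt{2g_X}\,\|\psi\|,\qquad\|\psi\|^2=2b_1b_2-B^2\le b^2+2g_Xb,\]
the last step by adjunction. So we may assume $b\le Q^2$.

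\emph{Suppose that $B$ parametrizes pairs linked by a cyclic isogeny of degree $n$.} Then $n\le Q^4$. At a cusp, each branch of $B$ has the form $(t^{e_1},\zeta t^{e_2})$ and meets $\Delta_X$ to order at most $e_1$. Since $X$ has $\lessapprox Q$ cusps, they contribute $\lessapprox Qb$.

For the other points, pull back to $X(Q)^2$. A component is the image of the graph of a primitive integer matrix $\gamma_0$ of determinant $n$, and has degree at least $n$. It suffices to show that it has $\lessapprox Qn$ non-cuspidal fixed points. These are transversal, and they correspond to $\Gamma(Q)$-conjugacy classes of elliptic matrices $\gamma\equiv\gamma_0\pmod Q$ of determinant $n$.

Let $f$ be the largest divisor of $Q$ modulo which $\gamma_0$ is scalar. Then $\gcd(f,n)=1$ and $f^2\mid4n-(\operatorname{tr}\gamma)^2$, so $f\le2\sqrt n$ if any $\gamma$ exists. There are $\lessapprox1+\sqrt n/f^2$ possible traces. For each, the class number bound gives $\lessapprox\sqrt n/f$ classes under $\operatorname{SL}_2(\Z)$. The centralizer of $\gamma_0$ in $\operatorname{SL}_2(\Z/Q)$ has order $\lessapprox Qf^2$. The product of these three bounds is $\lessapprox Qn$.

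\emph{Suppose that $B$ is not of this kind.} We adapt an argument of Edixhoven \cite{Edi}. Let $Y$ be an analytic component of the preimage of $B$ in $\mathbb H^2$, and let $G_Y$ be its stabilizer in $\operatorname{PSL}_2(\R)^2$. Both projections of $\Gamma_Y=G_Y\cap\Gamma_1(Q)^2$ have index at most $b$ in $\Gamma_1(Q)$. So the Lie algebra of $G_Y$ projects to $0$ or $\mathfrak{sl}_2$ in each factor. If it were nonzero, $Y$ would be a fibre or the graph of a rational matrix.

Thus $G_Y$ is discrete, and $\Gamma_Y$ has finite index in it because $\Gamma_Y\backslash Y$ has finite area. By Siegel's lower bound for covolumes of Fuchsian groups, the first projection of $G_Y$ contains that of $\Gamma_Y$ with index at most $7Q^2b$. Consider the pairs $(\gamma,\gamma')$ carrying $Y$ to some component, with $\gamma$ a primitive integer matrix. There are at most $b$ components modulo $\Gamma_1(Q)^2$, so $\det\gamma$ takes at most $7Q^2b^2$ values.

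If $B\subset(T_n^{\cyc}\times T_n^{\cyc})B$ for $k$ pairwise coprime integers $n>1$, composition produces $2^k$ such values. So there is a prime $\ell\nmid Q$, with $\ell\ll(\log Q)^2$, for which this inclusion fails for both $n=\ell$ and $n=\ell^2$. As $B$ is $\Q$-irreducible, it then shares no component with $(T\times T)B$, where $T=T_n^{\cyc}$.

These Hecke operators are central in $\operatorname{End}_\Q J_1(Q)$ \cite{Rib}. Hence
\[0\le B\cdot(T\times T)B=2(\deg T)^2b_1b_2-\|T\psi\|^2.\]
Since $(\ell+1)\dia\ell=T_\ell^2-T^{\cyc}_{\ell^2}$, it follows that $\|\psi\|\ll\ell b$.
\end{proof}

\subsection{An interpolation determinant}
\begin{proposition}\label{upper}
Let $X$ be as in Lemma \ref{adj}, with $a(F_1+F_2)-\Delta_X$ nef. Let $D_1,\dots,D_t$ be disjoint reduced divisors of degree $e$ whose points all have height $h$. Let $\delta$ be smaller than a suitable absolute constant, and suppose that
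\[\hat h(D_i)\le\delta eh,\qquad\max(a,n_\infty,t)\le\delta I/e,\qquad\log Q\le\delta h.\]
Then $\displaystyle h\ll\frac{I\log Q}{te}(1+\delta e)^2$.
\end{proposition}
\begin{proof}
Expand $\hat h(D_i)$ and use \eqref{pair} and Lemma \ref{adj}. Summing over unordered pairs of distinct points, we find
\begin{equation}\label{collide}
\sum_{\{x,y\}\subset D_i}g(x,y)\ge\frac{eh}{12}(1-O(\delta)).
\end{equation}
In particular $e\ge2$. Let $m,k,J$ be integers tending to infinity in fixed ratios, with $12\mid k$, $k=m/(8e)$ and $J\asymp\gamma m/(1+\delta e)$. Here $\gamma$ is a small absolute constant. Let $V$ be the space of forms of weight $(k,k)$ on $X\times X$ vanishing to order $m$ along $\Delta_X$.

\emph{Step 1: $V$ has a basis with $\sum\hgt F\ll m^3I\log Q$.} Work over a number field $K'$ over which $X$ and its cusp expansions are defined. Consider the lattice of all forms of weight $(k,k)$ with integral expansions, normed by $\max_{v\mid\infty}\|F\|_v$. The forms in one variable of weight divisible by $12$ make up a finitely generated module over $K'[E_4^3,\Delta]$. So the successive minima of our lattice are bounded independently of $m$.

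We reach $V$ by taking successive kernels of the maps
\[F\longmapsto\frac{Q^i}{i!}\,\partial_2^iF\big|_{\Delta_X}\qquad(0\le i<m),\qquad\partial=q\frac d{dq}.\]
On the previous kernel, this map takes values in the integral forms of weight $2k+2i$. These have rank $O(mI)$ over $K'$, and the nonzero ones have norm at least $1$. By Cauchy's estimate, the map has norm $Q^{O(m)}$. By Minkowski's first theorem, each step therefore increases the logarithm of the covolume by $O([K':\Q]m^2I\log Q)$. Passing to Euclidean norms costs $o(m^3)$ in total. Minkowski's second theorem now gives the basis.

\emph{Step 2: a nonzero determinant.} Put $\mathcal D=\sum D_i$. Our hypotheses give $kI/12>am+Jte$. So the line bundle defining $V$ stays ample after subtracting $J\mathcal D$ from either or both factors. By Serre vanishing and the Koszul complex, $V$ surjects onto the sections over $J\mathcal D\times J\mathcal D$ for large $m$.

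Introduce a variable $z_x$ for each $x\in\mathcal D$, and form
\[\Psi=\det\Bigl(\frac{\partial_1^i\,\partial_2^{i'}F_\nu}{i!\,i'!}(z_x,z_y)\Bigr).\]
The rows are indexed by $0\le i,i'<J$ and by the ordered pairs $x\ne y$ lying in a common $D_l$. By surjectivity, we can choose basis elements $F_\nu$ so that $\Psi\ne0$ at the point $z_x=x$.

A change of coordinate acts triangularly on the rows. So $\Psi$ is a modular form, of weight
\[k'=2(e-1)J^2(k+J-1)\]
in each variable. At a cusp with parameter $u=q^{1/w}$, row operations replace $\partial^i/i!$ by $w^{-i}u^i(d/du)^i/i!$, and $w\mid Q$. Together with Cauchy's estimate and Step 1, this gives
\[\hgt\Psi\ll\bigl(m^3I+te^2J^2(k+J)\bigr)\log Q.\]

\emph{Step 3: vanishing along diagonals.} Let $x\ne y$ lie in $D_l$, and let $z_x\to z_y$. Each of the $2J^2$ rows for $(x,y)$ and $(y,x)$ vanishes to order at least $m-2J$. For a third point $y'\in D_l$ and fixed $i'$, the $2J$ rows for $(x,y')$ and $(y,y')$ contribute $J^2$, as in a confluent Vandermonde determinant. The same holds for $(y',x)$ and $(y',y)$ with $i$ fixed. So $\Psi$ vanishes to order at least
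\[m'=2J^2(m-2J)+2(e-2)J^3=2J^2\bigl(m+(e-4)J\bigr).\]

\emph{Step 4: comparison.} Apply Lemma \ref{liou} and \eqref{collide}, and divide by $J^2teh/6$. Since $\log Q\le\delta h$, we obtain
\[\bigl(m+(e-4)J\bigr)(1-O(\delta))\le e(k+J)(1+O(\delta))+O\Bigl(\frac{m^3I\log Q}{J^2teh}\Bigr).\]
The terms $eJ$ cancel, up to $O(\delta eJ)$. If $\gamma$ and $\delta$ are small, the last term must be at least $m/2$. This is the stated bound.
\end{proof}

\section{Low degree points on modular curves}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
We derive a contradiction from \eqref{setup}. Let $X^\circ$ be a geometric component of $X_1(M,N)$. It is the quotient of $X_1(Q)$ by the diamond operators congruent to $1$ modulo $N$. Let $D$ be the part of $\mathbf x$ on $X^\circ$, of degree $e=d/\varphi(M)$. Put
\[\delta=d/Q,\qquad\mathfrak m=\min(M,\delta M^2),\qquad Y=1/(\delta^5Q)\ge Q^{5\eps_1}.\]
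Then $e\approx\delta N$ and $e/I\approx\delta/Q$. Theorem \ref{small} and Proposition \ref{lower} read
\[\hat h(D)\lessapprox\delta eh,\qquad h\gtrapprox Q/(\delta\mathfrak m)\ge N/\delta.\]

The cover $X^\circ\to X_0(N/M)$ is Galois. Its group $\mathcal N$ has order $\approx MQ$, and it acts freely away from the cusps because $4\mid N/M$. It acts through automorphisms of $\Z/M\oplus\Z/N$, so any two translates of $D$ are equal or disjoint. The scalars congruent to $1$ modulo $M$ form a central subgroup $Z$ of order $\approx N/M$. Let $A\subset\mathcal N$ be the stabilizer of $D$, and put $\alpha=\#A\le e$ and $z=\#(A\cap Z)$.

Suppose that a subgroup $A'$ stabilizes $t\le Q$ distinct translates of $D$. They descend to $X^\circ/A'$, where $e$, $I$ and $\hat h(D)$ are all divided by $\#A'$. This curve has $\lessapprox Q$ cusps and satisfies Lemma \ref{nef}. So Proposition \ref{upper} applies with $\delta Q^\eps$ in place of $\delta$, for every small $\eps>0$. Comparing its conclusion with the lower bound for $h$ gives
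\begin{equation}\label{final}
t\lessapprox\mathfrak m+\frac{\mathfrak m\delta^4N^2}{(\#A')^2},\qquad\text{where}\quad\mathfrak m\delta^4N^2\le\frac QY.
\end{equation}

First take $A'=A\cap Z$, which stabilizes every translate, and $t=\min(Q,[\mathcal N:A])$. The right side of \eqref{final} is at most $M+Q/Y$, so $t\ne Q$. Thus $t\approx MQ/\alpha\gtrapprox M^2/\delta$, which exceeds $\mathfrak m$ by a power of $Q$. Hence
\[\frac{M^2}\delta\lessapprox\frac{MQ}\alpha\lessapprox\frac{\mathfrak m\delta^4N^2}{z^2}.\]
Using $\mathfrak m\le\delta M^2$ and $\mathfrak m\le M$ in turn, we obtain
\begin{equation}\label{alpha}
\alpha\gtrapprox YMz^2,\qquad N\gtrapprox YM^2z^2.
\end{equation}

Now take $A'=A$ and the translates of $D$ by $Z$. Their number is $t\approx N/(Mz)\gtrapprox YM$, which again exceeds $\mathfrak m$ by a power of $Q$. So \eqref{final} gives $N/(Mz)\lessapprox Q/(Y\alpha^2)$, that is, $\alpha^2\lessapprox M^2z/Y$. This contradicts \eqref{alpha}.
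\end{proof}

\end{document}
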